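\documentclass[11pt]{amsart}
\usepackage{amssymb}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\SL{\mathrm{SL}}
\def\GL{\mathrm{GL}}
\def\Sp{\mathrm{Sp}}
\def\M{\mathrm{M}}
\def\sll{\mathfrak{sl}}
\def\g{\mathfrak{g}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lema}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title[Matrices of primes]{Matrices of primes with a prescribed
characteristic polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\geq3$ we show that, unless there is a $p$-adic obstruction, the
matrices with prime entries are Zariski dense among the $n\times n$
matrices with a prescribed monic integral characteristic polynomial.
More generally, we prove the conjecture of Bourgain, Gamburd and Sarnak
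for pairwise non-parallel linear functions on conjugacy classes of
matrices with minimal polynomial of degree at least three, on adjoint
and minuscule orbits of most Chevalley groups, and on certain thin
groups. The proof uses polynomial patterns in the primes along
two-dimensional unipotent orbits.

For $n\geq8$ we also determine the local conditions explicitly.
\end{abstract}

\maketitle

\section{Introduction}

Fix $n\geq3$ and a polynomial $P(x)=x^n+a_1x^{n-1}+\dots+a_n$ with
integer coefficients. Let $V_P$ be the variety of complex $n\times n$
matrices whose characteristic polynomial is $P$. We call an integer
\emph{prime} if its absolute value is a prime number, and we call a
matrix \emph{prime} if all its $n^2$ entries are. Signs have to be
allowed, because $\tr X^2$ bounds the entries of a matrix $X$ of
positive integers. We ask when $V_P$ contains many prime matrices.

\begin{theo} \label{thm:main}
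The prime matrices are Zariski dense in $V_P$ if and only if, for every
prime number $p$, there is a matrix with all entries in $\Z_p^\times$
whose characteristic polynomial is $P$.
\end{theo}

When $n$ is not too small, only $p=2$ imposes a condition, and the
criterion takes the following form.

\begin{theo} \label{thm:explicit}
Let $n\geq8$. The prime matrices are Zariski dense in $V_P$ if and only
if
\begin{equation} \label{eq:parity}
a_1\equiv n \pmod 2 \qquad\text{and}\qquad 2^{j-1}\mid a_j \quad
(2\leq j\leq n).
\end{equation}
\end{theo}

\begin{rem}
Condition (\ref{eq:parity}) is necessary for every $n$. For $n=3$ it is
not sufficient (Remark~\ref{rem:three}). We do not claim that the bound
$8$ is sharp. For $n=2$ and $P=x^2-2x$, the statement of
Theorem~\ref{thm:main} would imply the twin prime conjecture.
\end{rem}

These results concern a conjecture of Bourgain, Gamburd and Sarnak
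\cite[Conjecture~1.4]{BGS}. Let $\Gamma$ be a Zariski dense group of
integral points of a simply connected, absolutely almost simple
$\Q$-group $G$. Let $f_1,\dots,f_k$ be distinct irreducible elements of
$\Q[G]$ which are integral on $\Gamma$. The conjecture predicts that, in
the absence of congruence obstructions, the $f_i$ are simultaneously
prime on a Zariski dense subset of $\Gamma$.

The affine sieve of \cite{BGS,NS} produces almost primes. Primes have
been obtained in few cases. Nevo and Sarnak \cite[Theorems~1.4
and~5.2]{NS} showed that, for $n\geq3$ and $D\neq0$, prime matrices are
Zariski dense in the hypersurface $\det X=D$ exactly when
$2^{n-1}\mid D$, and they also treated single orbits under left
multiplication. Horesh and Nevo \cite{HN} extended the method to the
Pfaffian and to further hypersurfaces. Both papers reduce to one linear
equation in three or more primes. Quadrics in sufficiently many
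variables are accessible to the circle method; see for instance
\cite{Zhao,Green}. The variety $V_P$ is cut out by $n$ equations of
degrees $1,\dots,n$, and as far as we know only almost primes had been
found on it.

We shall prove the conjecture for linear functions on a large class of
orbits. Let $G$ be a connected semisimple $\Q$-group and $V$ a
nontrivial, absolutely irreducible representation defined over $\Q$. Let
$\Gamma\subset G(\Q)$ be a Zariski dense subgroup preserving a lattice
in $V(\Q)$, and let $v\in V(\Q)$. Affine-linear functions
$\ell_1,\dots,\ell_k$ on $V$, with rational coefficients, will be called
\emph{admissible} if
\begin{itemize}
\item their linear parts $L_1,\dots,L_k$ are nonzero and pairwise
non-proportional, and
\item they are integer valued on $\Gamma v$, and for every $q\geq1$
their product is coprime to $q$ at some point of $\Gamma v$.
\end{itemize}
The first condition excludes pairs such as $\ell$ and $\ell+2$, which
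lead back to twin primes. Put
\[
\Pi=\{\gamma\in\Gamma:\ \ell_1(\gamma v),\dots,\ell_k(\gamma v)
\text{ are all prime}\}.
\]

\begin{theo} \label{thm:orbits}
In each of the following cases, $\Pi$ is Zariski dense in $G$ for every
admissible family $\ell_1,\dots,\ell_k$.
\begin{enumerate}
\item[(i)] $G=\SL_n$, $\Gamma$ is arithmetic, $V=\sll_n$, and the minimal
polynomial of $v$ has degree at least $3$.
\item[(ii)] $G$ is split and simply connected, $\Gamma$ is arithmetic,
and $v\neq0$. Either $V$ is minuscule and $G$ has type $A_r$
$(r\geq2)$, $B_r$ $(r\geq3)$, $D_r$ $(r\geq4)$, $E_6$ or $E_7$; or $V$
is the adjoint representation and $G$ has type $B_r$ $(r\geq3)$, $D_r$
$(r\geq4)$, $E_6$, $E_7$, $E_8$ or $F_4$.
\item[(iii)] $G=H\times H$, with $H=\SL_n$ or $\Sp_n$ ($n$ even) acting on
$V=\M_n$ from both sides, $v=I$, and $\Gamma=\Delta\times\Delta$. Here
$\Delta\subset H(\Z)$ is a Zariski dense subgroup containing $I+mZ+tY$
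for all $m,t\in\Z$, for some linearly independent matrices $Y,Z$ with
$Y$ of rank at least $2$.
\end{enumerate}
\end{theo}

\begin{rem}
Case (ii) includes every nonzero orbit of $\SL_n(\Z)$ in
$\bigwedge^j\Z^n$, for $n\geq3$ and $0<j<n$. Case (iii) says that the
conjecture holds on $\Delta$ for non-parallel linear functions of the
matrix entries. It applies to all subgroups of finite index in
$\SL_n(\Z)$, $n\geq3$, and in $\Sp_n(\Z)$, $n\geq4$.

It also applies to thin groups. Let $U\subset\Sp_4(\Z)$ consist of the
$\left(\begin{smallmatrix}I&B\\0&I\end{smallmatrix}\right)$ with $B$
symmetric of trace zero. Each such $B$ is a multiple of an orthogonal
matrix. Take enough conjugates of $U$ in general position. By ping-pong
on $\mathbb{P}^3(\R)$, sufficiently deep subgroups of finite index in
them generate a Zariski dense free product. It has infinite index,
because $\Sp_4(\Z)$ has property~(T).
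\end{rem}

The analytic input is the following variant of the theorem of Tao and
Ziegler \cite{TZ} on polynomial patterns in the primes.

\begin{theo} \label{thm:patterns}
Let $d\geq1$ and $\psi_i(m,t)=b_it+Q_i(m)$ for $1\leq i\leq k$, where
$b_i\in\Z\setminus\{0\}$ and $Q_i\in\Z[m]$ has degree at most $d$. Let
$c_i$ be the coefficient of $m^d$ in $Q_i$. Suppose that the ratios
$c_i/b_i$ are distinct, and that no prime divides all the values of
$\psi_1\cdots\psi_k$ on $\Z^2$. Then the points of $\Z^2$ at which all
the $\psi_i$ are prime are Zariski dense in the plane.
\end{theo}

For $d=1$ this is due to Green, Tao and Ziegler \cite{GT,GTZ}, and for
$b_1=\dots=b_k=1$ it is in \cite{TZ}. The general case is deduced in
Appendix~\ref{app:patterns}, along the lines of Matthiesen,
Ter\"av\"ainen and Wang \cite{MTW}.

Conjugation by a unipotent group was used by Shah \cite{Shah} to put
polynomial coordinates on $V_P$ in a counting problem. Nevo and Sarnak
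\cite[\S1]{NS} noted that one-parameter unipotent orbits yield almost
primes, and linear equations in primes have been applied to cubic
surfaces, for example in \cite{WY}. What makes our argument work is that
the orbits in Theorem~\ref{thm:orbits} contain two-parameter unipotent
orbits that are cylinders over polynomial curves. On such a cylinder a
linear function has the form $bt+Q(m)$.

We first reduce Theorem~\ref{thm:main} to Theorem~\ref{thm:orbits}. We
then show that a cylinder can be translated so that
Theorem~\ref{thm:patterns} applies to it, and we construct the
cylinders. Theorem~\ref{thm:explicit} is proved in
Section~\ref{sec:local}. Our method gives Zariski density only, and no
asymptotic count.

\section{Reduction to a single orbit} \label{sec:reduction}

A matrix is \emph{cyclic} if its minimal and characteristic polynomials
coincide. Over any field, the cyclic matrices with characteristic
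polynomial $P$ are exactly the conjugates of the companion matrix $C$ of
$P$.

\begin{lema} \label{lem:cyclic}
Over $\C$ or $\Q_p$, every matrix is a limit of cyclic matrices with the
same characteristic polynomial.
\end{lema}

\begin{proof}
Put the matrix in rational canonical form, with ones on the subdiagonal
of each block. Replace each zero on the subdiagonal by $\epsilon\neq0$.
The result is block triangular with the same diagonal blocks, and the
first basis vector is a cyclic vector for it.
\end{proof}

Thus the conjugacy class of $C$ is dense in $V_P$, and $V_P$ is
irreducible. Since $\sll_n$ is an irreducible representation, this class
spans the affine hyperplane $\tr X=-a_1$. So no entry is constant on it.

If the prime matrices are dense in $V_P$, then for each $p$ one of them
has no entry equal to $\pm p$. This proves the necessity in
Theorem~\ref{thm:main}.

\begin{prop} \label{prop:orbit}
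Suppose that the local conditions of Theorem~\ref{thm:main} hold. Then
there is a cyclic matrix $X_0\in V_P\cap\M_n(\Z)$ such that, for every
$q\geq1$, some $\SL_n(\Z)$-conjugate of $X_0$ has all its entries
coprime to $q$.
\end{prop}

\begin{proof}
Some rational conjugate of $C$ has no zero entry. Hence, for all $p$
outside a finite set $S$, the matrix $C$ is $\GL_n(\Z_p)$-conjugate to a
matrix of units. For $p\in S$, the hypothesis and
Lemma~\ref{lem:cyclic} give $g_p\in\GL_n(\Q_p)$ such that
$g_p^{-1}Cg_p$ is a matrix of units. Take the lattice in $\Q^n$ whose
completion is $g_p\Z_p^n$ for $p\in S$ and $\Z_p^n$ otherwise. It is
stable under $C$. Let $X_0$ be the matrix of $C$ in a basis of it.

For every $p$, some $\GL_n(\F_p)$-conjugate of $X_0$ has no zero entry.
Conjugation by a diagonal matrix preserves this property, so the
conjugating matrix can be taken in $\SL_n(\F_p)$. Finally, $\SL_n(\Z)$
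maps onto $\prod_{p\mid q}\SL_n(\F_p)$.
\end{proof}

Put $v=X_0+(a_1/n)I\in\sll_n(\Q)$. The entries of $X-(a_1/n)I$ are $n^2$
affine-linear functions of $X\in\sll_n$. Since $n\geq3$, their linear
parts are pairwise non-proportional. By Proposition~\ref{prop:orbit} they
are admissible for $\Gamma=\SL_n(\Z)$. The minimal polynomial of $v$ has
degree $n$, and the map $g\mapsto gX_0g^{-1}$ from $\SL_n$ to $V_P$ is
dominant. So Theorem~\ref{thm:main} follows from
Theorem~\ref{thm:orbits}(i).

\section{Prime points on cylinders} \label{sec:cylinders}

Let $G$, $V$, $\Gamma$, $v$ and an admissible family $(\ell_i)$ be as in
the introduction. A \emph{cylinder} is a $\Q$-morphism $u$ from the
affine plane to $G$ such that $u(0,0)=e$, $u(\Z^2)\subset\Gamma$, and
\[
u(m,t)v=c(m)+tY.
\]
Here $c$ is required to be a $V$-valued polynomial of some degree
$d\geq1$, whose leading coefficient $Z$ is linearly independent of $Y$.

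\begin{prop} \label{prop:criterion}
Suppose that the unipotent elements of $\Gamma$ generate a Zariski dense
subgroup of $G$, and that there is a cylinder with the following
properties.
\begin{enumerate}
\item[(a)] For $i\neq j$, the function
$L_i(gY)L_j(gZ)-L_j(gY)L_i(gZ)$ is not identically zero on $G$.
\item[(b)] For each $i$, the closed set
\[
W_i=\{g\in G:\ \ell_i(gu(m,t)v)=0\text{ for all }m,t\}
\]
has codimension at least $2$.
\end{enumerate}
Then $\Pi$ is Zariski dense in $G$.
\end{prop}

The proof occupies the rest of this section. Condition (b) is used
through a line that avoids a set of codimension two, a device familiar
from strong approximation (cf.\ \cite[Lemma~1.1]{Wei}).

\subsection{Polynomial parameters on $\Gamma$.}
By \cite[Proposition~2.2]{Borel} there are unipotent elements
$\gamma_1,\dots,\gamma_M\in\Gamma$ such that the polynomial map
\[
\varphi(s)=\gamma_1^{s_1}\cdots\gamma_M^{s_M},\qquad s\in\C^M,
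\]
is dominant. Fix a $\Gamma$-stable lattice $V_\Z$ containing $v$, and an
integer $D\geq1$ such that every $D\ell_i$ is integral on $V_\Z$. We
replace $s,m,t$ by fixed integer multiples. Then we may assume that all
non-constant coefficients of $\varphi(s)$ and $u(m,t)$ map $V_\Z$ into
$DV_\Z$. It follows that
\begin{equation} \label{eq:integral}
\ell_i(\varphi(s)\gamma u(m,t)v)\in\Z[s,m,t],\qquad
\forall\,\gamma\in\Gamma.
\end{equation}
Write $f(g)=\prod_i\ell_i(gv)$.

\begin{lema} \label{lem:large}
There is a finite set $S_0$ of primes with the following property. For
every $p\notin S_0$ and every $\gamma\in\Gamma$, there exists
$s\in\Z^M$ with $p\nmid f(\varphi(s)\gamma)$.
\end{lema}

\begin{proof}
Expand $\ell_i(\varphi(s)x)=\sum_\nu\ell_{i,\nu}(x)s^\nu$. The
$\ell_{i,\nu}$ are affine-linear, and by (\ref{eq:integral}) they are
integral on $\Gamma v$. As $\varphi$ is dominant, their rational span
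contains $\ell_i\circ\gamma$ for every $\gamma\in\Gamma$. All the
functions $D\ell_i\circ\gamma$ are integral on $V_\Z$, so they lie in a
finitely generated group. Hence there is one integer $E\geq1$ with
\[
E\,\ell_i\circ\gamma\in\sum_\nu\Z\,\ell_{i,\nu},\qquad
\forall\,i,\ \forall\,\gamma\in\Gamma.
\]
Fix $\gamma_0\in\Gamma$ with $f(\gamma_0)\neq0$. For every
$x\in\Gamma v$, the number $E\ell_i(\gamma_0v)$ is then an integral
combination of the numbers $\ell_{i,\nu}(x)$. So if $p\nmid
Ef(\gamma_0)$, the polynomial $f(\varphi(s)\gamma)$ is nonzero modulo
$p$, whatever $\gamma$ is. If also $p>k\deg\varphi$, it cannot vanish on
all of $\F_p^M$.
\end{proof}

\subsection{Removing the fixed prime divisors.}

\begin{lema} \label{lem:translate}
Every nonempty Zariski open set $\Omega\subset G$ contains an element
$\delta\in\Gamma$ such that no prime divides all the values
$f(\delta u(m,t))$, $(m,t)\in\Z^2$.
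\end{lema}

\begin{proof}
Put $W=\bigcup_iW_i$. The variety $\{(s,g):\varphi(s)g\in W\}$ is
isomorphic to $\C^M\times W$. By (b), for all $g$ in a dense open subset
of $G$, the set
\[
W(g)=\{s\in\C^M:\varphi(s)g\in W\}
\]
has dimension at most $M-2$.

Let $q=2\prod_{p\in S_0}p$. The elements $\gamma\in\Gamma$ with
$f(\gamma)$ coprime to $q$ include a coset of the subgroup acting
trivially on $V_\Z/DqV_\Z$. So they are Zariski dense. Choose one of
them with $\gamma\in\Omega$ and $\dim W(\gamma)\leq M-2$. Let $S$ be the
finite set of primes dividing $f(\gamma)$. It is disjoint from $S_0$.

By Lemma~\ref{lem:large} and the Chinese remainder theorem, there is a
congruence class of vectors $\sigma\in\Z^M$ on which
$f(\varphi(\sigma)\gamma)$ is divisible by no prime of $S$. Since
$f(\gamma)\neq0$, we have $0\notin W(\gamma)$. The lines through $0$ that
meet $W(\gamma)$ therefore lie in a proper subvariety of $\C^M$. Choose
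$\sigma$ in the congruence class so that $\C\sigma$ misses $W(\gamma)$.

For each $i$, consider the coefficients of
$\ell_i(\varphi(r\sigma)\gamma u(m,t)v)$ as a polynomial in $m,t$. They
belong to $\Z[r]$ and have no common complex root. So the ideal they
generate in $\Z[r]$ contains a nonzero integer $R_i$. Put $R=\prod R_i$,
and choose $r\in\Z$ with
\[
\begin{array}{ll}
r\equiv1\pmod p&\text{if }p\in S,\\
r\equiv0\pmod p&\text{if }p\notin S,\text{ and }p\mid R\text{ or }p\leq kd.
\end{array}
\]
Put $\delta=\varphi(r\sigma)\gamma$. We can arrange that
$\delta\in\Omega$. Indeed this holds for $r=0$, and hence for all but
finitely many $r$.

If $p\in S$, then $f(\delta)\equiv f(\varphi(\sigma)\gamma)\not\equiv0
\pmod p$. If $p$ is a prime of the second kind, then $f(\delta)\equiv
f(\gamma)\not\equiv0\pmod p$. For any other $p$, the polynomial
$f(\delta u(m,t))$ is nonzero modulo $p$, because $p\nmid R$. Its degree
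is at most $kd<p$, so it does not vanish on all of $\F_p^2$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:criterion}.}
Let $\Omega\subset G$ be nonempty and Zariski open. As $V$ is
irreducible, no $L_i(gY)$ is identically zero. After shrinking $\Omega$,
we may assume that these functions, and those in (a), vanish nowhere on
$\Omega$. Take $\delta$ from Lemma~\ref{lem:translate}. The polynomials
$\psi_i(m,t)=\ell_i(\delta u(m,t)v)$ satisfy the hypotheses of
Theorem~\ref{thm:patterns}, with $b_i=L_i(\delta Y)$ and
$c_i=L_i(\delta Z)$. So $\delta u(m,t)\in\Pi$ for a Zariski dense set of
$(m,t)$. The closure of $\Pi$ therefore contains $\delta u(0,0)=\delta$.
It meets every $\Omega$, so it equals $G$. \qed

\section{Construction of cylinders}

In all three cases of Theorem~\ref{thm:orbits}, the unipotent elements
of $\Gamma$ generate a normal subgroup that meets each almost simple
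factor of $G$ in an infinite group. This subgroup is therefore Zariski
dense. It remains to find cylinders satisfying (a) and (b).

We use Lemmas~\ref{lem:separate} and~\ref{lem:irreducible}, which are
proved in Appendix~\ref{app:reps}. The first is a criterion for (a). The
second is combined with the following observation.

\begin{lema} \label{lem:codim}
Let $G$ be simply connected. If the functions $\ell_i(gv)$ are
irreducible in $\C[G]$, then every cylinder satisfies {\rm(b)}.
\end{lema}

\begin{proof}
The ring $\C[G]$ is factorial, and its units are the constants. Suppose
that $W_i$ contains a hypersurface. For $x=u(m,t)v$, the function
$\ell_i(gx)$ is a right translate of $\ell_i(gv)$. Both are irreducible
and vanish on that hypersurface, so $\ell_i(gx)=\kappa\ell_i(gv)$ for
some $\kappa\in\C$. Then $L_i(g(x-\kappa v))$ does not depend on $g$.
Since $V$ is irreducible and nontrivial, $x=\kappa v$. Thus all the
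points $u(m,t)v$ lie in $\C v$, which contradicts the independence of
$Y$ and $Z$.
\end{proof}

\subsection{Conjugacy classes of matrices.}
Consider case (i), and write $X=v$. There is a rational column vector
$a$ such that $a,Xa,X^2a$ are linearly independent. Choose a rational row
vector $b$ with
\[
ba=bXa=0,\qquad bX^2a=1.
\]
Put $N=ab$ and $Y=[N,X]=a(bX)-(Xa)b$. Multiplying out gives
\[
NY=YN=N^2=0,\qquad Y^2=-N,\qquad NXY=-N,\qquad YXN=N.
\]
Hence $(\ad N)^2X=0$ and
\[
(\ad Y)^3X=-3Y^2XY+3YXY^2=-6N,\qquad (\ad Y)^4X=0.
\]
So conjugation by $\exp(mY+tN)$ sends $X$ to
\begin{equation} \label{eq:cubic}
X+tY+m[Y,X]+\tfrac12m^2[Y,[Y,X]]-m^3N.
\end{equation}
After $m$ and $t$ are replaced by fixed multiples, $\exp(mY+tN)$ lies in
$\Gamma$ for all integers $m,t$. We obtain a cylinder with $d=3$, whose
two directions are multiples of $Y$ and $Y^2$.

\subsubsection*{Condition {\rm(a)}.}
The matrix $Y$ has rank at most $2$, and $Y^2\neq0=Y^3$. So it is
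conjugate over $\C$ to $E_{12}+E_{2n}$, where the $E_{ij}$ are the matrix
units. Thus $Y\wedge Y^2$ is conjugate to
\[
E_{12}\wedge E_{1n}+E_{2n}\wedge E_{1n}.
\]
The two summands have different weights, so both lie in the submodule
generated by $Y\wedge Y^2$. Permuting indices, we see that
$E_{1,n-1}\wedge E_{1n}$ lies in it too. The highest weight vector of
$\sll_n$ is $E_{1n}$, and its nonzero images under the negative simple
root vectors are multiples of $E_{2n}$ and $E_{1,n-1}$. So
Lemma~\ref{lem:separate} gives (a).

\subsubsection*{Condition {\rm(b)}.}
Suppose that $W_i$ contains an irreducible hypersurface $\Sigma$. By
(\ref{eq:cubic}), $\Sigma$ is a component of the zero set of each of the
two nonzero functions
\[
L_i(gNg^{-1})\qquad\text{and}\qquad\ell_i(gXg^{-1}).
\]
The first zero set is right invariant under the parabolic subgroup $Q$
that stabilizes both $\C a$ and $\ker b$. The second is right invariant
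under $\exp(\C X)$. Both groups are connected, so both stabilize
$\Sigma$.

The stabilizer of $\Sigma$ is thus a proper closed subgroup containing
$Q$. Such a subgroup stabilizes $\C a$ or $\ker b$. But $X$ preserves
neither: $Xa\notin\C a$, and $Xa\in\ker b$ while $X^2a\notin\ker b$.
This contradiction proves (b).

\subsection{Minuscule and adjoint orbits.}
In case (ii) the highest weight of $V$ is fundamental. By
Lemmas~\ref{lem:separate}, \ref{lem:irreducible} and~\ref{lem:codim},
every cylinder satisfies (a) and (b).

Let $\g$ be the Lie algebra of $G$. It suffices to find a
two-dimensional abelian space $\mathfrak s\subset\g(\Q)$ of nilpotent
elements such that
\[
N^2v=0\quad\text{and}\quad Nv\neq0,\qquad
\forall\,N\in\mathfrak s\setminus\{0\}.
\]
Then $\exp(N)v=v+Nv$. So $\exp(mN_1+tN_2)$ is a cylinder with $d=1$, for
a suitably scaled basis $N_1,N_2$ of $\mathfrak s$.

We shall use the following remark. Let $\mathfrak s'\subset\g(\Q)$ be a
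subspace such that $N\mapsto Nw$ is injective on $\mathfrak s'$, for some
$w$ in the orbit of a highest weight vector. Injectivity is an open
condition on $[w]\in\mathbb P(V)$. The closure of $G[v]$ contains $[w]$,
and $G(\Q)$ is Zariski dense. Hence $N\mapsto Nv$ is injective on some
$G(\Q)$-conjugate of $\mathfrak s'$.

\subsubsection*{Minuscule representations.}
Choose a subalgebra $\sll_3\subset\g$ generated by long root vectors.
Every coroot acts on $V$ with eigenvalues in $\{0,\pm1\}$. So $V$ is a
sum of trivial, standard and dual standard representations of $\sll_3$,
not all trivial. After an automorphism of $\sll_3$, we may assume that
the standard one occurs.

Let $\mathfrak s'$ be spanned by $E_{13}$ and $E_{23}$. Its elements have
square zero on $V$. Let $w$ be a weight vector of $V$ whose
$\sll_3$-weight is that of the third standard basis vector. Then
$E_{13}w$ and $E_{23}w$ are independent. As $V$ is minuscule, $w$ is
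conjugate to a highest weight vector. So a conjugate of $\mathfrak s'$
serves as $\mathfrak s$.

\subsubsection*{Adjoint representations.}
In the listed types there is a subalgebra $\sll_4\subset\g$ generated by
long root vectors. Let $\mathfrak s'$ be spanned by
$E_{14},E_{24},E_{34}$, and let $w=E_{41}$. The three brackets with $w$
are $E_{11}-E_{44}$, $E_{21}$ and $E_{31}$, which are independent. After
conjugating $\mathfrak s'$, we may therefore assume that
$N\mapsto[N,v]$ is injective on it.

Every nonzero $N\in\mathfrak s'$ is conjugate to a long root vector. For
such an element, the kernel of $(\ad N)^2$ is the orthogonal complement
of $N$ for the Killing form. So we can take for $\mathfrak s$ any
rational two-dimensional subspace of $\mathfrak s'\cap v^\perp$.

\subsection{Two-sided orbits.}
In case (iii) the matrix $I+Y$ is unipotent, since $\det(I+tY)=1$ for
all $t$. The map $u(m,t)=(I+mZ+tY,\,I)$ is a cylinder with $d=1$.

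By Lemma~\ref{lem:irreducible}, applied to the standard representation,
each $\ell_i$ is irreducible in $\C[H]$. Hence $\ell_i(gh^{-1})$ is
irreducible in $\C[H\times H]$, and Lemma~\ref{lem:codim} gives (b).

For (a), we first find $x\in\C^n$ with $Yx$ and $Zx$ independent. If
there were none, then $Zx=\kappa(x)Yx$ whenever $Yx\neq0$. By linearity,
$\kappa(x)=\kappa(x')$ whenever $Yx$ and $Yx'$ are independent. Since $Y$
has rank at least $2$, the function $\kappa$ would be constant, and $Z$
would be a multiple of $Y$.

The group $H$ is transitive on nonzero vectors and on nonzero covectors.
The closure of $\C^\times H$ contains a matrix of rank one, as one sees
along a regular cocharacter. So it contains a matrix $x\xi$, with $\xi$ a
nonzero covector. The submodule generated by $Y\wedge Z$ therefore
contains $(Yx)\xi\wedge(Zx)\xi$, and by transitivity it contains this
element for every $\xi$.

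Take $\xi$ to be a highest weight covector, and apply the last assertion
of Lemma~\ref{lem:separate} to $Yx\wedge Zx$. This yields the vectors
required by that lemma for the simple roots of the first factor. The
same argument with transposed matrices yields them for the second
factor. Hence (a) holds.

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:orbits}.}
We have verified the hypotheses of Proposition~\ref{prop:criterion} in
all three cases. This proves Theorem~\ref{thm:orbits}. By
Section~\ref{sec:reduction}, it also proves Theorem~\ref{thm:main}. \qed

\section{Computation of the local conditions} \label{sec:local}

\subsection{The prime $2$.}

\begin{prop} \label{prop:two}
The local condition at $2$ is equivalent to (\ref{eq:parity}).
\end{prop}

\begin{proof}
A matrix of odd entries has trace congruent to $n$ modulo $2$. Its
$j\times j$ minors are divisible by $2^{j-1}$, as one sees by
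subtracting one row from the others. So (\ref{eq:parity}) is necessary.

Conversely, let $X$ have first row $(-a_j/2^{j-1})_{j=1}^n$, subdiagonal
entries $2$, and all other entries zero. It is integral, with
characteristic polynomial $P$. If $X\equiv0\pmod2$, replace it by its
conjugate in which the $(2,1)$ entry is $1$ and the last $n-1$ entries of
the first row are doubled. In either case the reduction modulo $2$ has
rank one and trace $n$.

Matrices of rank one with the same trace are conjugate. So this
reduction is conjugate to the matrix of ones. It remains to lift the
conjugating matrix to $\GL_n(\Z_2)$.
\end{proof}

\subsection{Odd primes.}

\begin{prop} \label{prop:odd}
Let $p$ be odd and $n\geq8$. Every monic $P\in\F_p[x]$ of degree $n$ is
the characteristic polynomial of a cyclic matrix with no zero entry.
\end{prop}

We need a supply of matrices with computable cofactors. Let
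$f=(f_1,\dots,f_r)$ be a basis of the polynomials of degree less than
$r$, with each $f_i$ monic of degree $r-1$. For monic $\chi$ of degree
$r$, define $A=A(f,\chi)$ by
\[
xf_j=\chi+\sum_if_iA_{ij}.
\]
This is the matrix of multiplication by $x$ on $\F_p[x]/(\chi)$. So it has
characteristic polynomial $\chi$, and
$(1,\dots,1)(xI-A)^{-1}=f/\chi$. The differences of its columns are the
coordinates of the polynomials $x(f_j-f_{j'})$, and they do not depend on
$\chi$. By varying $\chi$ we can add an arbitrary constant to each row.

Put $r=n-4\geq4$. Take $A=A(f,\chi)$ of size $r$ and $A'=A(g,\chi')$ of
size $4$, and set
\[
X=\begin{pmatrix}A&B\\J&A'^{\,\mathsf T}\end{pmatrix},
\]
where $J$ is the $4\times r$ matrix of ones. Since $J$ has rank one, the
Schur complement formula gives
\begin{equation} \label{eq:block}
\det(xI-X)=\chi\chi'-\sum_{i,j}B_{ij}f_ig_j.
\end{equation}
Differentiating with respect to $B_{ij}$ shows that each $f_ig_j$ is a
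cofactor of $xI-X$. These products have no common root. So every
eigenspace of $X$ is a line, and $X$ is cyclic.

\subsubsection*{Choice of the diagonal blocks.}
Take $f_i=x^{i-1}(x-1)^{r-i}$. Then $x(f_{j+1}-f_j)=f_{j+1}$. So the first
row of $A$ is constant, say $(a,\dots,a)$. For $i\geq2$, the $i$th row is
$(h_i,\dots,h_i,h_i+1,\dots,h_i+1)$, with the jump at the diagonal. We
may choose any $a\neq0$ and any $h_i\notin\{0,-1\}$, and then $A$ has no
zero entry.

For $\eta=\pm1$ take
\begin{align*}
g_1&=x(x-1)^2, & g_3&=g_1-\eta x(x-1)+1,\\
g_2&=x^2(x-1), & g_4&=g_1+(1-\eta)x(x-1)-x-1.
\end{align*}
At $x=0$ and $x=1$, the polynomial $g_3$ takes the values $1,1$, and
$g_4$ takes the values $-1,-2$. It follows that $g$ is a basis.

Let $p\geq5$. A row of $A'$ has only four entries, so we can shift it to
have no zero entry. By varying $a$ and $h_2$ we can give $\tr A$ any
value.

Let $p=3$. Then
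\begin{align*}
x(g_2-g_1)&=g_2,\\
x(g_3-g_1)&=(1-\eta)g_1+g_2-g_3-g_4,\\
x(g_4-g_1)&=(-1-\eta)g_1+g_2-g_3-g_4.
\end{align*}
Hence, for a suitable $\chi'$,
\[
A'=\begin{pmatrix}\eta&\eta&1&-1\\1&-1&-1&-1\\-1&-1&1&1\\-1&-1&1&1
\end{pmatrix}.
\]
Now $\tr A+\tr A'$ equals $a+\eta$ plus a constant, and so it takes all
three values.

In both cases we can choose $A$ and $A'$, without zero entries, so that
$\chi\chi'-P$ has degree at most $n-2$.

\subsubsection*{Choice of the block $B$.}
By (\ref{eq:block}) it remains to solve
\[
\sum_{i,j}B_{ij}f_ig_j=\chi\chi'-P
\]
with all $B_{ij}\neq0$. We use the basis $e_\nu=x^\nu(x-1)^{r+2-\nu}$,
$0\leq\nu\leq r+2$, of the polynomials of degree at most $n-2$. We have
$f_ig_1=e_i$ and $f_ig_2=e_{i+1}$. For $j=3,4$, the product $f_ig_j$ is a
combination of $e_{i-1},\dots,e_{i+2}$. Its coefficients at $e_{i-1}$ and
$e_{i+2}$ are nonzero, because $g_j(0)g_j(1)\neq0$.

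Since $p\geq3$, an equation $\alpha y+\beta y'=c$ with $\alpha\beta\neq0$
always has a solution with $yy'\neq0$. Put $B_{11}=B_{r2}=1$, and put
$B_{i3}=B_{i4}=1$ for $3\leq i\leq r-2$. Choose the pairs
$(B_{i3},B_{i4})$ for $i=1,2,r,r-1$, in this order, so as to match the
coefficients of $e_0,e_1,e_{r+2},e_{r+1}$ respectively. Since $r\geq4$,
these four indices are distinct, and no choice disturbs an earlier one.
Finally, for $2\leq\nu\leq r$, choose $(B_{\nu1},B_{\nu-1,2})$ so as to
match the coefficient of $e_\nu$. This proves
Proposition~\ref{prop:odd}. \qed

\subsection{Proof of Theorem~\ref{thm:explicit}.}
For odd $p$, the matrix given by Proposition~\ref{prop:odd} is conjugate
to the reduction of the companion matrix $C$. Lifting the conjugating
matrix to $\GL_n(\Z_p)$ shows that the local condition at $p$ holds. The
theorem now follows from Theorem~\ref{thm:main} and
Proposition~\ref{prop:two}. \qed

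\begin{rem} \label{rem:three}
The polynomial $x^3+3x^2+2x+4$ satisfies (\ref{eq:parity}), but it is
obstructed at $3$. Indeed, a $3\times3$ matrix over $\F_3$ with entries
$\pm1$ and trace zero has a constant diagonal entry $\epsilon$. If
$a_2=2$, the three products $x_{ij}x_{ji}$, $i<j$, have sum $1$. So they
are $1,1,-1$ in some order. The terms $x_{12}x_{23}x_{31}$ and
$x_{13}x_{32}x_{21}$ then cancel, and the determinant is
$\epsilon^3-\epsilon=0$.
\end{rem}

\appendix

\section{Polynomial patterns with unequal slopes} \label{app:patterns}

For a finitely supported function $F$ on $\Z$ and $s\geq2$, let
$\|F\|_s$ be its unnormalized Gowers norm. For an interval $I$ put
$\|F\|_{U^s(I)}=\|F1_I\|_s/\|1_I\|_s$. We quote two results. The first is
\cite[Proposition~3.1]{MTW}, which rests on work of Peluse
\cite{Peluse}.

\begin{theo} \label{thm:neumann}
Let $P_1,\dots,P_k\in\Z[m]$ have degree $d\geq1$ and distinct leading
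coefficients. There are $s\geq2$ and $K\geq1$ with the following
property. Let $C$ be a sufficiently large constant, let $N$ be large, and
let $F_0,\dots,F_k$ be bounded by $1$ and supported in
$I=[-CN^d,CN^d]$. Then for every $1\leq j\leq k$,
\[
\Big|\sum_{t\in\Z}\sum_{m=1}^NF_0(t)\prod_{i=1}^kF_i(t+P_i(m))\Big|
\ll N^{d+1}\big(N^{-1}+\|F_j\|_{U^s(I)}\big)^{1/K}.
\]
\end{theo}

Let $\Lambda$ be the von Mangoldt function, and put
$\Lambda_w(y)=\prod_{p<w}\frac{p}{p-1}1_{p\nmid y}$.

\begin{theo} \label{thm:uniform}
Let $w=\exp((\log T)^{1/10})$. For all $s\geq2$ and $A>0$,
\[
\|\Lambda-\Lambda_w\|_{U^s([1,T])}\ll_{s,A}(\log T)^{-A}.
\]
\end{theo}

Leng \cite[Theorem~6]{Leng} proves this with the Siegel model of
$\Lambda$ in place of $\Lambda_w$. The two models agree if there is no
exceptional character. If there is one, of conductor $q$, they differ by
$O(q^{-c})$ in this norm, for some $c=c(s)>0$ \cite[Theorem~2.5]{TT}.
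By Siegel's theorem, $q\gg_A(\log T)^A$ for every $A$.

\subsubsection*{Proof of Theorem~\ref{thm:patterns}.}
Changing signs, we may assume that all $b_i>0$. Put $B=\prod b_i$, and
choose $(m_0,t_0)$ such that all the $e_i=\psi_i(m_0,t_0)$ are coprime to
$B$. For a large integer $E$, substitute
\[
(m,t)\longmapsto(m_0+Bm,\ t_0+t+Em^d).
\]
This is a polynomial automorphism of the plane, so it preserves Zariski
density. It transforms $\psi_i$ into $b_i(t+P_i(m))+e_i$, where
\[
P_i(m)=\frac{Q_i(m_0+Bm)-Q_i(m_0)}{b_i}+Em^d\in\Z[m].
\]
The $P_i$ have degree $d$, with distinct leading coefficients
$B^dc_i/b_i+E$. We again denote the new polynomials by $\psi_i$. They are
positive for $m,t\geq1$. Their product still has no fixed prime divisor:
for $p\mid B$ use the origin, and for $p\nmid B$ the substitution is a
bijection modulo $p$.

Let $\mathcal B$ be the box $1\leq m\leq N$, $1\leq t\leq N^d$. Choose
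$T\asymp N^d$ bounding all the $\psi_i$ on $\mathcal B$, and let $w$ be as
in Theorem~\ref{thm:uniform}. Put $F=(\Lambda-\Lambda_w)1_{[1,T]}$. We
expand the indicator function of $e_i+b_i\Z$ in additive characters. Since
multiplication by a character preserves $\|\cdot\|_s$, we get
\[
\|F(b_i\,\cdot\,+e_i)\|_s=\|F1_{e_i+b_i\Z}\|_s\leq\|F\|_s.
\]
Both $\Lambda$ and $\Lambda_w$ are $O(\log N)$ on $[1,T]$. We replace
$\Lambda$ by $\Lambda_w$ in one factor at a time. By
Theorem~\ref{thm:neumann} with $F_0=1_{[1,N^d]}$, and
Theorem~\ref{thm:uniform} with $A$ large,
\begin{equation} \label{eq:model}
\sum_{\mathcal B}\prod_i\Lambda(\psi_i)=
\sum_{\mathcal B}\prod_i\Lambda_w(\psi_i)+o(N^{d+1}).
\end{equation}

For squarefree $q$, let $\rho(q)$ be the proportion of points of
$(\Z/q\Z)^2$ at which $\prod\psi_i$ vanishes. Then $\rho$ is
multiplicative, $\rho(p)<1$ for all $p$, and $\rho(p)\leq k/p$ for
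$p\nmid B$. For $q\leq N$, the number of points of $\mathcal B$ with
$q\mid\prod\psi_i$ is $\rho(q)N^{d+1}+O(qN^d)$. Apply the fundamental
lemma of the sieve \cite[Theorem~6.9]{FI} with level $N^{1/4}$. Since
$\log N/\log w\to\infty$, the sum on the right of (\ref{eq:model}) equals
\[
(1+o(1))\,N^{d+1}\prod_{p<w}(1-\rho(p))(1-1/p)^{-k}+o(N^{d+1})
\gg N^{d+1}.
\]

Proper prime powers contribute $O(N^{1+d/2}(\log N)^k)$ to the left side
of (\ref{eq:model}). So all the $\psi_i$ are prime at $\gg
N^{d+1}(\log N)^{-k}$ points of $\mathcal B$. A fixed nonzero polynomial
has only $O(N^d)$ zeros in $\mathcal B$, and Zariski density follows.
\qed

\section{Two lemmas on irreducible representations} \label{app:reps}

Here $G$ is a connected complex semisimple group, with a fixed Borel
subgroup and maximal torus. Let $V$ be a nontrivial irreducible
representation, with highest weight $\lambda$ and highest weight vector
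$v_\lambda$. For a simple root $\alpha$, let $f_\alpha$ be a root vector
for $-\alpha$.

\begin{lema} \label{lem:separate}
Let $Y,Z\in V$. Suppose that the submodule of $\bigwedge^2V$ generated by
$Y\wedge Z$ contains $v_\lambda\wedge f_\alpha v_\lambda$ for every
simple root $\alpha$. Then for any independent linear forms $L,L'$ on
$V$, the function $L(gY)L'(gZ)-L'(gY)L(gZ)$ is not identically zero on
$G$.

If $\lambda$ is fundamental, the hypothesis holds whenever $Y\wedge
Z\neq0$.
\end{lema}

\begin{proof}
If the function is zero, then $L\wedge L'$ vanishes on the submodule.
Consider the rational function $L(gv_\lambda)/L'(gv_\lambda)$ on $G$. By
the quotient rule, it is killed by the left invariant vector field $\xi$
whenever $v_\lambda\wedge\xi v_\lambda$ lies in the submodule. This
applies to the Borel subalgebra and to all the $f_\alpha$, which together
generate the Lie algebra. So the ratio is constant. Since $Gv_\lambda$
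spans $V$, the forms $L$ and $L'$ are proportional, a contradiction.

Now let $\lambda$ be fundamental. Then $f_\alpha v_\lambda\neq0$ for
exactly one simple root $\alpha$. By the Borel fixed point theorem, the
closure of the orbit of the plane $\C Y+\C Z$ in the Grassmannian
contains a Borel-stable plane. The Pl\"ucker vector of that plane lies in
the submodule. Such a plane is spanned by $v_\lambda$ and a second weight
vector, which some positive simple root vector sends to a nonzero
multiple of $v_\lambda$. So it is spanned by $v_\lambda$ and
$f_\alpha v_\lambda$.
\end{proof}

\begin{lema} \label{lem:irreducible}
Let $G$ be simply connected and $\lambda$ fundamental. Let $F$ be the sum
of a constant and a function $\tr(Ag|_V)$, where $A$ is a nonzero
endomorphism of $V$. Then $F$ is irreducible in $\C[G]$.
\end{lema}

\begin{proof}
Suppose that $F=F_1F_2$. Decompose $F_1$ and $F_2$ into matrix
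coefficients of irreducible representations $V_\mu$. Consider the finite
set consisting of $0$, $\lambda$, the highest weights $\mu$ that occur,
and their pairwise sums. Choose a regular dominant cocharacter $\tau$
such that $\langle\cdot,\tau\rangle$ is injective on this set.

For nonzero $\Phi\in\C[G]$, let $\deg\Phi$ be the degree in $z$ of
$\Phi(g\tau(z)h)$. This is a Laurent polynomial with coefficients in the
domain $\C[G\times G]$, so $\deg$ is additive on products. A nonzero
function $\tr(A'g|_{V_\mu})$ has degree $\langle\mu,\tau\rangle$. Indeed,
its coefficient in that degree is $\tr(A'g\pi h)$, where $\pi$ is the
projection onto the highest weight line, and the operators $g\pi h$ span
$\mathrm{End}(V_\mu)$.

Let $\mu_j$ be the weight of largest degree that occurs in $F_j$. Then
$\langle\lambda,\tau\rangle=\langle\mu_1+\mu_2,\tau\rangle$, and so
$\lambda=\mu_1+\mu_2$. As $\lambda$ is fundamental, one of the $\mu_j$ is
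zero. Every nonzero dominant weight has positive degree, so that $F_j$
is constant.
\end{proof}

\end{document}
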